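# Non-vanishing of central L-values for a positive proportion of Maass forms on GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we prove that $L(1/2,\pi)\neq0$ for a positive proportion of the level one Hecke–Maass cusp forms on $\mathrm{GL}(n)$, ordered by eigenvalue. We also prove that the average order of vanishing at $s=1/2$ is bounded, and we determine the order of magnitude of the second moment. The results are unconditional and use no harmonic weights.

## 1. Results

Fix $n\ge3$ and put $d=n(n+1)/2-1$. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_n(\mathbb A_{\mathbb Q})$ that is unramified at every place, and write its gamma factor as
$$L_\infty(s,\pi)=\prod_{j=1}^n\Gamma_{\mathbb R}(s+\nu_j).$$
These representations correspond to the Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$ (to the even ones, if $n$ is even). Let $\mathcal F(T)$ be the set of those with $\|\nu\|\le T$. Weyl's law [Mü, LV] gives $|\mathcal F(T)|\asymp T^d$.

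Throughout, $T$ is large and constants may depend on $n$.

**Theorem 1.** There is $c>0$ such that
$$\#\{\pi\in\mathcal F(T):\ |L(\tfrac12,\pi)|\ge c(\log T)^{-1/2}\}\ \ge\ c\,|\mathcal F(T)|.$$

**Theorem 2.** There is $c>0$ such that, uniformly in $r\ge1$,
$$\#\{\pi\in\mathcal F(T):\ \operatorname{ord}_{s=1/2}L(s,\pi)\ge r\}\ \ll\ e^{-cr}|\mathcal F(T)|.$$
In particular, the average order of vanishing is $O(1)$.

**Theorem 3.** We have $\sum_{\pi\in\mathcal F(T)}|L(\frac12,\pi)|^2\asymp|\mathcal F(T)|\log T$.

### Previous results

For $\mathrm{GL}(2)$, positive-proportion non-vanishing goes back to Iwaniec–Sarnak [IS] and Kowalski–Michel [KM]. The latter also proved bounded average analytic rank. Maass forms on $\mathrm{GL}(2)$ are treated in [Li, BHS].

For $\mathrm{GL}(3)$, Huang–Liu–Xu [HLX] obtained a positive proportion, even in short spectral windows, with each form weighted by $L(1,\pi,\mathrm{Ad})^{-1}$. The known bounds for this weight do not convert their result into a positive natural density. See [WW] for the level aspect.

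For general $n$, Tsuzuki [T2] proved the existence of forms of large level with non-vanishing $L$-values. Blomer–Thorner [BT] studied families ordered by level or by analytic conductor $Q$. They bounded the average order of vanishing by $O(\log Q/\log\log Q)$. With harmonic weights they obtained $O(\log\log Q)$ in the conductor family and for prime level. For families ordered by $\|\nu\|$, Assing–Jana [AJ] proved mean square bounds for individual coefficients $\lambda_\pi(p^l)$.

To my knowledge, Theorem 1 is the first positive-proportion result for Maass forms on $\mathrm{GL}(n)$ with $n\ge4$, with or without weights, and the first in natural density for $n=3$. Theorem 2 appears to be the first $O(1)$ bound for the average order of vanishing of such forms for general $n$. I do not compute the constants, and the family differs from those in [BT].

### Method

The starting point is Tsuzuki's treatment of central values on $\mathrm{SO}_0(m,2)$ in [T1]. He avoids the Petersson formula by building the $L$-function, together with an arbitrary Hecke operator, into a Poincaré series. He estimates the geometric side only where it converges absolutely. After the main orbits are subtracted, the remainder is entire. The functional equation bounds it on the other side of the critical strip, and the Phragmén–Lindelöf principle carries the saving to the centre.

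In §5 we apply this scheme to a Poincaré series over integral $n\times n$ matrices. We integrate it over part of the diagonal instead of taking a Fourier coefficient. The resulting spectral weights are then at most $1$, which is what gives natural density. The arbitrary Hecke operator lets us insert a Selberg mollifier.

The other ingredient is an unweighted mean value theorem for Hecke operators of length up to $T^{n-1/n-\varepsilon}$, proved in §3. It uses large multiplicities, as in Sarnak–Xue [SX], and a test function supported within $1/T$ of the identity, as in [AJ].

## 2. Preliminaries

The letter $B$ denotes a constant depending only on $n$, whose value may change. We write $d_k$ for the $k$-fold divisor function.

### 2.1. L-functions

Write $L(s,\pi)=\sum\lambda_\pi(m)m^{-s}$ and $L(s,\pi)^{-1}=\sum\mu_\pi(h)h^{-s}$. We use the following facts about everywhere unramified cusp forms on $\mathrm{PGL}_k$, for $2\le k\le n$.

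* The function $L(s,\pi)$ is entire of finite order, and $(L_\infty L)(s,\pi)=\overline{(L_\infty L)(1-\bar s,\pi)}$ [GJ].
* We have $|\operatorname{Re}\nu_j|\le\frac12-\frac1{n^2+1}$, and the Satake parameters at $p$ have modulus at most $p^{1/2}$ [LRS].
* The representation $\pi_\infty$ is generic [Sha], and hence is a full spherical principal series [V].

### 2.2. Lattices

Put $G=\mathrm{PGL}_n(\mathbb R)$, $K=\mathrm{PO}(n)$, $\Gamma=\mathrm{PGL}_n(\mathbb Z)$ and $X=\Gamma\backslash G$. We view $X$ as the space of lattices of row vectors modulo homothety.

The standard Siegel set consists of the elements $uak$, where $u$ is a bounded upper unipotent matrix, $k\in K$, and $a=\operatorname{diag}(a_i)$ satisfies $y_i:=a_i/a_{i+1}\ge\sqrt3/2$. Let $X(Y)\subset X$ be the image of the part where all $y_i\le Y$. We use three standard facts from reduction theory.

* Every fixed Siegel set maps to $X$ with bounded multiplicity.
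* A lattice with successive minima $l_1\le\dots\le l_n$ has a *reduced basis* $e_i$. This means that $|e_i|\asymp l_i$ and that the $i$-th coordinate of any vector $v$ is $O(|v|/l_i)$. The same holds uniformly for any norm.
* The covolume one lattices with minima $\asymp l_i$ have measure $O(\prod_{i<j}l_i/l_j)$.

### 2.3. Hecke operators

A *Hecke operator* is a finitely supported function $\phi(\Lambda')$ of the finite index sublattices $\Lambda'\subset\Lambda$, depending only on the group $\Lambda/\Lambda'$. It acts on functions on $X$ by
$$(\phi v)(\Lambda)=\sum_{\Lambda'\subset\Lambda}\phi(\Lambda')v(\Lambda').$$
Its eigenvalue on $\pi$ is denoted by $\hat\phi(\pi)$. Its *length* is the largest index in its support. Define
$$|\phi|_\infty=\max_{\Lambda'}|\phi(\Lambda')|\,[\Lambda:\Lambda']^{n/2},\qquad \tau(\phi)=\sum_{a\ge1}\phi(a\Lambda),$$
$$\|\phi\|_2^2=\sum_{\Lambda',\Lambda''\text{ homothetic}}\phi(\Lambda')\overline{\phi(\Lambda'')}.$$
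By Hermite normal form, the number of sublattices of index $h$ lies between $h^{n-1}$ and $h^n$.

Let $H_m$ be $m^{-(n-1)/2}$ times the indicator of index $m$. Define $E_h$ by $\sum E_hh^{-s}=(\sum H_mm^{-s})^{-1}$. The eigenvalues of these operators are $\lambda_\pi(m)$ and $\mu_\pi(h)$. By Tamagawa's identity [Shi, Theorem 3.21], $E_h$ is multiplicative, and $E_{p^j}$ is $(-1)^jp^{-j(n-j)/2}$ times the indicator of $\Lambda/\Lambda'\cong(\mathbb Z/p)^j$. Thus $E_h$ is supported on index $h$ and bounded by $1$.

Macdonald's Plancherel theorem [Ma] states that
$$\tau(\phi)=\int\hat\phi\,d\mathfrak m,\qquad \|\phi\|_2^2=\int|\hat\phi|^2\,d\mathfrak m,\qquad \mathfrak m=\prod_p\mathfrak m_p. \tag{1}$$
Here $\mathfrak m_p$ is a probability measure on the Satake parameters $\{\alpha\in(S^1)^n:\prod\alpha_j=1\}$. It is invariant under multiplying $\alpha$ by an $n$-th root of unity.

## 3. A mean value theorem

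**Lemma 4.** Fix $C\ge1$. Let $1\le N_2\le N_1\le T^n$ and $\varrho=N_1^{1/n}/T$. Let $\mathcal N(\Lambda)$ count the pairs $(\Lambda',\gamma)$, with $\gamma\in\mathrm{GL}_n(\mathbb R)$ not scalar, such that:

* $\Lambda'\subset\Lambda$ has index in $[N_2,2N_2)$;
* $\Lambda'\gamma\subset\Lambda$ has index in $[N_1,2N_1)$;
* $\|\gamma-\theta I\|\le C\theta/T$, where $\theta=|\det\gamma|^{1/n}$.

Then
$$\int_{X(CT)}\mathcal N(\Lambda)\,d\Lambda\ll_C(N_1N_2)^{n/2}\big(\varrho+T\varrho^{n^2}\big)(\log T)^B.$$

*Proof.* **Step 1: coordinates.** Give $\Lambda$ covolume one. Let $l_1\le\dots\le l_n$ and $r_1\le\dots\le r_n$ be the successive minima of $\Lambda$ and $\Lambda'$, rounded down to powers of $2$. We have $r_1\ge l_1\gg T^{-n}$, $\prod l_i\asymp1$ and $\prod r_i\asymp N_2$. So there are $O((\log T)^{2n})$ possibilities for these numbers, and we fix one. Put
$$z_{ij}=r_j/l_i,\qquad z_i=z_{ii},\qquad \theta_0=(N_1/N_2)^{1/n}\in[1,T].$$
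Round $\theta\asymp\theta_0$ up to a multiple of $\theta_0/T$. It then takes $O(T)$ values.

Fix a reduced basis $e_i$ of $\Lambda$. The lattice $\Lambda'$ has at least $\prod_{i<j}r_j/r_i$ bases $b_j$ with $|b_j|\ll r_j$: start from a reduced basis and add multiples of earlier vectors to later ones. For each such basis write
$$b_j=\sum_ib_{ij}e_i,\qquad b_j\gamma=\sum_ia_{ij}e_i.$$
The integers $a_{ij},b_{ij}$ determine $\Lambda'$, the basis and $\gamma$. They satisfy $\|(a_{ij},b_{ij})\|_\theta\ll z_{ij}$, where
$$\|(a,b)\|_\theta=\max\big(|b|,\ T|a-\theta b|/\theta_0\big).$$

**Step 2: a planar lattice.** Let $\kappa_1\le\kappa_2$ be the successive minima of $\mathbb Z^2$ for this norm. Then $\kappa_1\ge1$ and $\kappa_1\kappa_2\asymp T/\theta_0$. The number of choices for $(a_{ij},b_{ij})$ is $O(\Phi(z_{ij}))$, where
$$\Phi(z)=\max(1,z/\kappa_1)\max(1,z/\kappa_2).$$

If there is any solution, then
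$$z_i\gg\kappa_1\ \text{ for all }i,\qquad z_{1n}\gg\kappa_2. \tag{2}$$
Indeed, if $z_i/\kappa_1$ were small, the matrix $(b_{ij})$ would have a zero block of size $(n-i+1)\times i$ and would be singular. If $z_{1n}/\kappa_2$ were small, all the vectors $(a_{ij},b_{ij})$ would lie on one line, and $\gamma$ would be scalar.

The number of values of $\theta$ with $\kappa\le\kappa_1<2\kappa$ is $O(\theta_0\kappa^2)$. To see this, let $(a,b)$ be a shortest vector, with $b\ge0$. If $b=0$, then $T\ll\theta_0\kappa$ and the claim is trivial. For each $1\le b<2\kappa$ there are $O(\theta_0b)$ possible values of $a$, and each pair $(a,b)$ allows $O(\kappa/b)$ values of $\theta$. Summing over $b$ proves the claim.

Now multiply the number of choices by the measure of the lattices $\Lambda$, and divide by the number of bases. A fixed $\theta$ contributes $O(W)$ to the integral, where
$$W=\prod_{i<j}\frac{l_ir_i}{l_jr_j}\prod_{i,j}\Phi(z_{ij})=\prod_i\Phi(z_i)\prod_{i<j}g(z_{ji},z_{ij}),\qquad g(u,v)=\frac uv\Phi(u)\Phi(v).$$

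**Step 3: bounding $W$.** For $\omega\ge1$ we have $\Phi(u/\omega)\le\Phi(u)$ and $\Phi(\omega v)\le\omega^2\Phi(v)$. Hence $g(u/\omega,\omega v)\le g(u,v)$. For $i<j$ we have $z_{ji}\le\min(z_i,z_j)$ and $z_{ji}z_{ij}=z_iz_j$. Therefore
$$g(z_{ji},z_{ij})\le\rho_{ij}\Phi(z_i)\Phi(z_j),\qquad \rho_{ij}=\min(z_i/z_j,\ z_j/z_i).$$
Put $q_i=z_i/\kappa_2$, so that $\prod q_i\asymp(\kappa_1\varrho)^n$. Using (2), we obtain
$$W\ll N_2^n\kappa_1^{-n^2}\prod_i\max(1,q_i)^n\prod_{i<j}\rho_{ij}. \tag{3}$$

Let $k$ be the number of $i$ with $q_i>1$. Suppose first that $k\ge1$. Keep only the factors $\rho_{ij}$ for which exactly one of $q_i,q_j$ exceeds $1$. The two products in (3) are then together at most $(\prod q_i)^k\ll(\kappa_1\varrho)^{nk}$.

Suppose next that $k=0$. By (2),
$$\Phi(z_{1n})\ll\frac{z_{1n}^2}{\kappa_1\kappa_2},\qquad \Phi(z_{n1})\ll\frac{\min(z_1,z_n)}{\kappa_1}.$$
Thus $g(z_{n1},z_{1n})\ll\min(q_1,q_n)\Phi(z_1)\Phi(z_n)$, and in (3) we may replace $\rho_{1n}$ by $\min(q_1,q_n)$. If the smallest $q_i$ has $i\notin\{1,n\}$, we also keep the appropriate one of $\rho_{1i},\rho_{in}$. In either case the products are $\ll\min q_i\ll\kappa_1\varrho$.

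We have shown that $W\ll N_2^n\kappa_1^{-n^2}(\kappa_1\varrho)^e$ for some $e\in\{1,n,2n,\dots,n^2\}$. Given $e$, the range $\kappa\le\kappa_1<2\kappa$ therefore contributes
$$\ll\theta_0N_2^n\,\kappa^{2-n^2+e}\varrho^e.$$
If $e<n^2$, this is $O(\theta_0N_2^n\varrho)$. If $e=n^2$, it is $O(TN_2^n\varrho^{n^2})$, because $\theta_0\kappa^2\ll T$. Finally, $\theta_0N_2^n\le(N_1N_2)^{n/2}$, and there are $O(\log T)$ dyadic values of $\kappa$. ∎

**Proposition 5.** If $\phi$ has length at most $N\le T^n$, then
$$\sum_{\pi\in\mathcal F(T)}|\hat\phi(\pi)|^2\ll T^d\left(\|\phi\|_2^2+|\phi|_\infty^2\Big(\frac{N^{1/n}}T+\frac{N^n}{T^{n^2-1}}\Big)(\log T)^B\right).$$

*Proof.* **Step 1: many slowly varying vectors.** By §2.1, the restriction of $\pi_\infty$ to $K$ is $L^2$ of the real flag manifold, which has dimension $n(n-1)/2$. Let $V_\pi\subset L^2(X)$ be the sum of the $K$-types of $\pi_\infty$ on which the positive Laplacian $\Delta_K$ is at most $T^2$. Weyl's law on the flag manifold gives
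$$\dim V_\pi\gg T^{n(n-1)/2}.$$

Let $D_i$ be an orthonormal basis of the Lie algebra of $G$ adapted to the Cartan decomposition, and put $|\nabla v|^2=\sum|D_iv|^2$. We have $-\sum D_i^2=2\Delta_K-\mathcal C$, where the Casimir operator $\mathcal C$ acts on $\pi_\infty$ by a scalar $O(T^2)$. Hence every unit vector $v\in V_\pi$ satisfies $\|\nabla v\|\ll T$.

Choose a smooth $f\ge0$ on $G$ with $\int f=1$ and $f\ll T^{n^2-1}$, supported within $c_1/T$ of the identity. Put $(R_fv)(x)=\int f(g)v(xg)\,dg$. If $c_1$ is a small constant, then $\|R_fv-v\|\le1/4$.

**Step 2: the cusp.** We use the argument of Gelfand and Piatetski-Shapiro. Let $x$ be in the Siegel set, with $y_i>Y$. Let $S$ range over the matrices supported on the upper right $i\times(n-i)$ block with entries in $[0,1]$. Cuspidality gives $\int v((1+S)x)\,dS=0$. Also $\|x^{-1}Sx\|\ll1/Y$. Therefore
$$|v(x)|\ll\frac1Y\int\!\!\int_0^1|\nabla v|\big((1+tS)x\big)\,dt\,dS.$$
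The points $(1+tS)x$ lie in a fixed larger Siegel set. Squaring and integrating, we get $\|v\|_{L^2(X\setminus X(Y))}\ll T/Y$. Take $Y=CT$ with $C$ a large constant. Then
$$\|R_fv\|_{L^2(X(CT))}\ge\tfrac12. \tag{4}$$

**Step 3: Bessel's inequality.** For $y\in X$ put $f_{\Lambda'}(y)=\sum_{g\in G:\ \Lambda'g=y}f(g)$, and let $\mathcal K_\Lambda=\sum_{\Lambda'\subset\Lambda}\phi(\Lambda')f_{\Lambda'}$. Unfolding gives
$$\int_X\mathcal K_\Lambda(y)v(y)\,dy=\hat\phi(\pi)(R_fv)(\Lambda).$$
Apply Bessel's inequality to the union of orthonormal bases of the spaces $V_\pi$. Integrating over $\Lambda\in X(CT)$ and using (4), we find
$$T^{n(n-1)/2}\sum_{\pi\in\mathcal F(T)}|\hat\phi(\pi)|^2\ll\int_{X(CT)}\|\mathcal K_\Lambda\|^2\,d\Lambda.$$
Unfolding again,
$$\|\mathcal K_\Lambda\|^2=\sum_{\Lambda',\Lambda''\subset\Lambda}\phi(\Lambda')\overline{\phi(\Lambda'')}\sum_{\substack{\gamma\in G\\ \Lambda'\gamma=\Lambda''\text{ in }X}}\int_Gf(\gamma g)f(g)\,dg.$$
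The last integral is $O(T^{n^2-1})$, and it vanishes unless $\gamma$ is within $O(1/T)$ of the identity.

The terms with $\gamma=1$ contribute $O(T^{n^2-1}\|\phi\|_2^2)$. In every other term, lift $\gamma$ to a matrix that carries $\Lambda'$ exactly onto $\Lambda''$ and is a positive multiple of a matrix near $I$. By symmetry we may assume that $\Lambda''$ has the larger index. Split the two indices into dyadic ranges and apply Lemma 4. Since $n^2-1-n(n-1)/2=d$, the proposition follows. ∎

We shall use only the following special case, which holds because $n\ge3$:
$$\sum_{\pi\in\mathcal F(T)}|\hat\phi(\pi)|^2\ll T^d\big(\|\phi\|_2^2+T^{-1/4}|\phi|_\infty^2\big)\qquad\text{if }N\le T^{(n+1)/2}. \tag{5}$$

## 4. Second moments

The next lemma uses the Fourier method familiar from the smoothed Selberg sieve.

**Lemma 6.** Let $\ell\ge1$ and $t\in\mathbb R$. Let $V_1,V_2$ be smooth functions supported in $[-n,n]$, with $C^4$-norms at most $1$. Put
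$$\phi_1=\sum_m\frac{H_m}{m^{1/2+it}}V_1\Big(\frac{\log m}\ell\Big),\qquad \phi_2=\sum_h\frac{E_h}{h^{1/2+it}}V_2\Big(\frac{\log h}\ell\Big).$$
Then $\|\phi_1\phi_2\|_2\ll1$ and $\|\phi_1\|_2^2+\|\phi_2\|_2^2\ll\ell$.

*Proof.* Write $V_j(y)=\int\widetilde V_j(\xi)e^{-(1+i\xi)y}d\xi$, where $\widetilde V_j(\xi)\ll(1+|\xi|)^{-4}$. Put $s_j=\frac12+it+(1+i\xi_j)/\ell$. Then $\hat\phi_1\hat\phi_2$ is the integral, against $\widetilde V_1(\xi_1)\widetilde V_2(\xi_2)$, of the finite product
$$\prod_{p\le e^{n\ell}}F_p,\qquad F_p(\alpha)=\prod_{j=1}^n\frac{1-\alpha_jp^{-s_2}}{1-\alpha_jp^{-s_1}}.$$

Since $n\ge3$, homogeneous polynomials in $\alpha$ of degree $1$ or $2$ have $\mathfrak m_p$-mean zero. Also $\int|\sum\alpha_j|^2d\mathfrak m_p=\|H_p\|_2^2=1+O(1/p)$. Expanding $F_p$ therefore gives
$$\int|F_p|^2d\mathfrak m_p=1+|p^{-s_1}-p^{-s_2}|^2+O(p^{-3/2}).$$
Put $\Delta=1+|\xi_1-\xi_2|$. Splitting at $\log p=\ell/\Delta$ and $\log p=\ell$, Mertens' estimates give
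$$\sum_p|p^{-s_1}-p^{-s_2}|^2\le\sum_p\frac{\min\big(4,(\Delta\log p/\ell)^2\big)}{p^{1+2/\ell}}\le4\log\Delta+O(1).$$
So $\prod F_p$ has $L^2(\mathfrak m)$-norm $O(\Delta^2)$. The first bound now follows from (1) and Minkowski's inequality.

For $\phi_1$ or $\phi_2$ alone, the local integral is $1+p^{-1-2/\ell}+O(p^{-3/2})$. The product of these is $O(\ell)$. ∎

Fix a smooth $P:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define
$$M(s,\pi)=\sum_h\frac{\mu_\pi(h)}{h^s}P\Big(\frac{\log h}{\log Z}\Big),\qquad D_0(\pi)=\sum_h\frac{\lambda_\pi(h)}{\sqrt h}P\Big(\frac{\log h}{\log Z}\Big).$$

**Proposition 7.** Let $3\le Z\le T^{1/(16n)}$. Let $s=\frac12+\sigma+it$ with $|\sigma|\le\sigma_0:=1/(2n^2+2)$. Then
$$\sum_{\pi\in\mathcal F(T)}|L(s,\pi)M(s,\pi)|^2\ll T^{d+B|\sigma|}\Big((1+|t|)\frac{\log T}{\log Z}\Big)^B. \tag{6}$$
Moreover,
$$\sum_{\pi\in\mathcal F(T)}\Big(|L(\tfrac12,\pi)|^2+|M(\tfrac12,\pi)|^2+|D_0(\pi)|^2\Big)\ll T^d\log T. \tag{7}$$

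*Proof.* Put $\ell=\log T$, and omit $\pi$ from the notation. Choose a smooth, real, even function $g$ of integral $1$, supported in $[-\frac1{10},\frac1{10}]$. Define
$$\mathcal G(z)=e^{z^2}\int g(y)T^{zy}dy,\qquad J(s)=\frac1{2\pi i}\int_{(3)}L(s+z)\frac{L_\infty(s+z)}{L_\infty(s)}\mathcal G(z)\frac{dz}z.$$
A contour shift and the functional equation give
$$L_\infty(s)L(s)=L_\infty(s)J(s)+\overline{L_\infty(1-\bar s)J(1-\bar s)}.$$
We have $\operatorname{Re}(s+\nu_j)\ge\sigma_0$, and likewise for $1-\bar s$. So for $0\le\operatorname{Re}z\le20n$, Stirling's formula yields
$$\frac{L_\infty(1-\bar s)}{L_\infty(s)}\ll\big(T(1+|t|)\big)^{n|\sigma|},\qquad \frac{L_\infty(s+z)}{L_\infty(s)}\ll\big(T(1+|t|)\big)^{n\operatorname{Re}z/2}e^{B|z|}.$$

Let $V$ be smooth, equal to $1$ on $[0,\frac n2+\frac15]$, and supported in $[-1,\frac n2+\frac3{10}]$. Put
$$D(s)=\sum_m\lambda_\pi(m)m^{-s}V(\log m/\ell).$$
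In $J$, write $L=D+(L-D)$. For the term $L-D$, move the contour to $\operatorname{Re}z=20n$. The resulting power of $T$ is at most
$$-(\tfrac n2+\tfrac15)(20n-2)+10n^2+2n=-n+\tfrac25<-1.$$
For the term $D$, move the contour to $z=(1+i\xi)/\ell$. On this line $\mathcal G(z)e^{B|z|}\ll(1+|\xi|)^{-6}$. Altogether,
$$|L(s)|\ll T^{n|\sigma|}(1+|t|)^B\left(\frac1T+\sum_\pm\int_{\mathbb R}\Big|D\Big(\frac12\pm\sigma+it+\frac{1+i\xi}\ell\Big)\Big|\frac{d\xi}{(1+|\xi|)^6}\right). \tag{8}$$

Multiply by $|M(s)|$. The term $1/T$ is harmless, because $M(s)\ll Z^2$. The product of $M(s)$ with the value of $D$ in (8) is the eigenvalue of an operator $\phi_1\phi_2$ as in Lemma 6, with
$$V_1(y)=V(y)T^{\mp\sigma y}e^{-(1+i\xi)y},\qquad V_2(y)=P(y\ell/\log Z)\,T^{-\sigma y}.$$
The product of the two $C^4$-norms is $\ll T^{B|\sigma|}(1+|\xi|)^4(\ell/\log Z)^4$.

This operator has length at most $T^{(n+1)/2}$. There are at most $h^n$ intermediate lattices of index $h$, so
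$$|\phi_1\phi_2|_\infty\le\sup|V_1|\sup|V_2|\sum_{h\le Z}h^{n+(n-1)/2}\le T^{1/8}\sup|V_1|\sup|V_2|.$$
Now (5), Lemma 6 and Minkowski's inequality in $\xi$ give (6).

The same argument without $M$, using the second bound of Lemma 6, bounds the first sum in (7). The other two sums are bounded directly by (5) and Lemma 6 with $\ell=\log Z$. ∎

## 5. The twisted first moment

### 5.1. The test function

Fix a small closed ball in $G/K$ that is disjoint from its nontrivial $\Gamma$-translates, and let $\Omega\subset G$ be its preimage. Write Langlands' spectral decomposition of $L^2(X/K)$ [MW2] as $\int d\varpi$, with normalized Hecke eigenfunctions $e_\varpi$. Put
$$w(\varpi)=\int_\Omega|e_\varpi(x)|^2dx.$$
For a cusp form $\pi$ we have $0\le w(\pi)\le1$.

Let $\Psi\not\equiv0$ be a symmetric Paley–Wiener function on $\{\nu\in\mathbb C^n:\sum\nu_j=0\}$ that is non-negative for imaginary $\nu$. Set
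$$\Psi_s(\nu)=\Psi\Big(\frac\nu T\Big)\prod_{i\ne j}\frac{\nu_i-\nu_j-1}T\ \prod_j\frac{-(s+\nu_j-1)^2}{T^2}.$$
For bounded $\operatorname{Re}\nu$ and any $a>0$, we have $\Psi_s(\nu)\ll_a(1+|s|)^{2n}(1+\|\nu\|/T)^{-a}$.

Let $k_s$ be the inverse spherical transform of $\Psi_s$. It is a polynomial in $s$. By the spherical Paley–Wiener theorem [He, Ch. IV, §7], it is smooth and supported within $O(1/T)$ of $K$. The Plancherel density at $\nu=i(t_j)$ is a constant times $\prod_{i<j}(t_i-t_j)\tanh\frac\pi2(t_i-t_j)$. The inversion formula and dominated convergence therefore give
$$k_s\ll T^d(1+|s|)^{2n},\qquad \mathcal V:=\operatorname{vol}(\Omega)\,k_{1/2}(1)\sim c_0T^d,\quad c_0>0. \tag{9}$$

**Proposition 8.** There is $\eta>0$ with the following property. If $\phi$ is supported on a single index $h$ and its values are bounded by $1$, then
$$\sum_{\pi\text{ cuspidal}}\Psi_{1/2}(\nu_\pi)\,w(\pi)\,L(\tfrac12,\pi)\,\hat\phi(\pi)=\mathcal V\sum_{m\ge1}\frac{\tau(H_m\phi)}{\sqrt m}+O(h^BT^{d-\eta}).$$

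The proof occupies the rest of this section. We study the function
$$I(s)=\int\Psi_s(\nu_\varpi)\,L(s,\varpi)\,\hat\phi(\varpi)\,w(\varpi)\,d\varpi.$$
By unitarity, $|\hat\phi(\varpi)|\le h^n$. In this section, $\lesssim$ means $\ll$ up to a factor $h^B(1+|s|)^B$.

### 5.2. The spectral side

By Mœglin–Waldspurger [MW1], every residual representation of $\mathrm{GL}_k$ is a quotient of a representation induced from
$$\pi'|\cdot|^{(b-1)/2}\otimes\dots\otimes\pi'|\cdot|^{(1-b)/2},$$
with $\pi'$ cuspidal and $b\ge2$. Two of its archimedean parameters differ by $1$. Hence $\Psi_s$ vanishes on every $\varpi$ whose inducing data have a residual factor.

The remaining $\varpi$ are induced from unitary cusp forms $\pi_i|\cdot|^{it_i}$ on $\mathrm{GL}_{n_i}$, with $\sum n_i=n$. For these, $L(s,\varpi)=\prod L(s+it_i,\pi_i)$. Poles come only from the factors $\zeta(s+\nu_j)$ with $n_i=1$. The last product in $\Psi_s$ cancels them, so $\Psi_s(\nu_\varpi)L(s,\varpi)$ is entire.

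Jana and Kamber [JK, Theorem 1] prove that, for fixed spherical inducing data, the integral of $w(\varpi)$ over any unit ball of the continuous parameter is $O(\log(2+\|\nu\|)^{n-1})$. Combine this with Weyl's law for the factors $\mathrm{GL}_{n_i}$. The part of the spectrum of type $(n_i)$ with $\|\nu\|\le U$ then has $w$-mass
$$\ll U^{d-\sum_{i<j}n_in_j+\varepsilon}\le U^{d-(n-1)+\varepsilon} \tag{10}$$
when there are at least two factors. The cuspidal part has $w$-mass $O(U^d)$.

We have $L(s,\varpi)\ll1$ for $\operatorname{Re}s\ge\frac32+\varepsilon$. On any fixed line $\operatorname{Re}s\le-\frac12-\varepsilon$, the functional equation and Stirling's formula give
$$L(s,\varpi)\ll(1+|s|+\|\nu\|)^{n(1/2-\operatorname{Re}s)}.$$
Apply the Phragmén–Lindelöf principle to $\prod_j(s+\nu_j-1)^2L(s,\varpi)$. This gives bounds in vertical strips that are polynomial in $s$ and $\nu$. In particular,
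$$\Psi_{1/2}(\nu)L(\tfrac12,\varpi)\ll_a T^{n/2+\varepsilon}(1+\|\nu\|/T)^{-a}.$$

Together with (10), these estimates have three consequences.

* **(a)** $I(s)$ is entire, with polynomial growth in vertical strips.
* **(b)** On $\operatorname{Re}s=\frac12-n$ we have $T^{n(s-1/2)}I(s)\lesssim T^d$.
* **(c)** The non-cuspidal part of $I(\frac12)$ is $\lesssim T^{d-(n-2)/2+\varepsilon}$.

### 5.3. The geometric side

On $\operatorname{Re}s=\frac12+n$, expand $L(s,\varpi)$ as a Dirichlet series and apply the pre-trace formula to each term. This gives
$$I(s)=\sum_A\frac{(H_m\phi)(\mathbb Z^nA)}{m^s}\int_\Omega k_s(x^{-1}Ax)\,dx,\qquad m=\frac{|\det A|}h. \tag{11}$$
Here $A$ runs over the nonsingular integer matrices modulo $\pm1$ with $h\mid\det A$. The coefficients satisfy $|(H_m\phi)(\mathbb Z^nA)|\le h^nm^{-(n-1)/2}$.

Fix $x\in\Omega$ and $R\ge1$, and consider the block $R^n\le|\det A|<(2R)^n$. Every contributing $A$ lies within $O(R/T)$ of the set
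$$\{r\,xkx^{-1}:\ R\le r\le2R,\ k\in\mathrm O(n)\},$$
which has dimension $n^2-d$. Cover this set by balls of radius $1+R/T$. This shows that the number of contributing $A$ is $O(R^{n^2-d}(1+R/T)^d)$.

Note that $n^2/2-d=1-n/2$. So for $|\operatorname{Re}s-\frac12|\le n$, the terms of (11) in this block, multiplied by $T^{n(s-1/2)}$, have absolute sum
$$\lesssim T^d\,R^{1-n/2}\,(T/R)^{n(\operatorname{Re}s-1/2)}\,(1+R/T)^d. \tag{12}$$
In particular, (11) converges absolutely on $\operatorname{Re}s=\frac12+n$.

### 5.4. Moving the remainder to the centre

This is the step modelled on [T1]. Let $I_0(s)$ be the part of (11) with $|\det A|\le T^n$. It is a finite sum, so
$$\mathcal R(s)=T^{n(s-1/2)}\big(I(s)-I_0(s)\big)$$
is entire, with polynomial growth in vertical strips.

On $\operatorname{Re}s=\frac12+n$, summing (12) over dyadic $R\ge T$ gives $\mathcal R(s)\lesssim T^{d-(n-2)/2}$. On $\operatorname{Re}s=\frac12-n$, fact (b) and (12) for $R\le T$ give $\mathcal R(s)\lesssim T^d$. By the Phragmén–Lindelöf principle,
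$$I(\tfrac12)=I_0(\tfrac12)+O\big(h^BT^{d-(n-2)/4}\big). \tag{13}$$

It remains to evaluate $I_0(\frac12)$. Put $R_0=T^{1/(n^2+3)}$. By (12), the terms with $|\det A|>R_0^n$ contribute $\lesssim T^dR_0^{-1/2}$. The other contributing matrices have entries $O(R_0)$, so there are $O(R_0^{n^2})$ of them.

Let $A$ be one of these that is not scalar, and put $r=|\det A|^{1/n}$. Normalize $|\det x|=1$ and put $Q=xx^t$. If $k_{1/2}(x^{-1}Ax)\neq0$, then
$$AQA^t-r^2Q=O(R_0^2/T).$$
The linear map $Q\mapsto AQA^t$ on symmetric matrices has an integer matrix in the standard basis. It is not scalar, as one sees by testing it on matrices of rank one. So it differs from $r^2\,\mathrm{Id}$ by at least $1/2$ in some entry.

Consequently $Q$ lies within $O(R_0^2/T)$ of a hyperplane through the origin. By passing to the cone over $\Omega$, we see that such $x$ have measure $O(R_0^2/T)$. The non-scalar matrices therefore contribute $\lesssim T^{d-1}R_0^{n^2+2}=T^d/R_0$.

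The scalar matrices $A=aI$ with $a\le R_0$ give the main term of Proposition 8, apart from a tail that is $\lesssim T^d\sum_{a>R_0}a^{-n^2/2}$. Together with (13) and (c), this proves Proposition 8. ∎

## 6. Proofs of the theorems

Take $Z=T^\delta$, where $0<\delta\le1/(16n)$ is fixed. Choose $\delta$ so small that the errors in Proposition 8, summed over all indices up to $Z^{n-1}$, total $o(T^d)$.

### Proof of Theorem 1

Apply Proposition 8 to $\phi=E_h$ and sum over $h$. This gives
$$\sum_\pi\Psi_{1/2}(\nu_\pi)w(\pi)(LM)(\tfrac12,\pi)=\mathcal V\sum_{m,h}\frac{\tau(H_mE_h)}{\sqrt{mh}}P\Big(\frac{\log h}{\log Z}\Big)+o(T^d).$$
The number $\tau(H_mE_h)$ vanishes unless $mh$ is an $n$-th power. By (1), its modulus is at most $d_n(m)d_n(h)$. So the double sum is dominated by $\sum_ad_{2n}(a^n)a^{-n/2}$, which converges because $n\ge3$.

Since $\sum_{mh=k}H_mE_h=0$ for $k>1$, the double sum tends to $1$ by dominated convergence. By (9), the left side is asymptotic to $c_0T^d$.

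By Cauchy–Schwarz and (6), applied with $2^jT$ in place of $T$,
$$\sum_{\pi\in\mathcal F(2^jT)}|(LM)(\tfrac12,\pi)|\ll(2^jT)^d(1+j)^B.$$
Recall that $w(\pi)\le1$ and that $\Psi_{1/2}$ decays faster than any power of $\|\nu\|/T$. So for a large enough constant $C$, the forms outside $\mathcal F(CT)$ contribute at most $c_0T^d/2$ in modulus. Hence
$$\sum_{\pi\in\mathcal F(CT)}|(LM)(\tfrac12,\pi)|\gg T^d. \tag{14}$$

By (7), the forms with $|L(\frac12,\pi)|<c(\log T)^{-1/2}$ contribute $O(cT^d)$ to (14). For small $c$, the remaining forms still contribute $\gg T^d$. By Cauchy–Schwarz and (6), there are $\gg T^d$ of them. Replacing $T$ by $T/C$ and decreasing $c$ completes the proof. ∎

### Proof of Theorem 2

Put $F_\pi(s)=L(s,\pi)M(s,\pi)$. On $\operatorname{Re}s=\frac12$, (6) gives
$$\sum_{\pi\in\mathcal F(T)}|F_\pi(s)-1|^2\ll T^d(1+|s|)^B.$$
The $k$-th Dirichlet coefficient of $F_\pi-1$ vanishes for $k\le\sqrt Z$, and its modulus is always at most $d_{2n}(k)\sqrt k$. So on $\operatorname{Re}s=3$ the same sum is $O(T^d/Z)$. Apply the Phragmén–Lindelöf principle to the vector $(F_\pi(s)-1)_\pi$. For $0<\sigma\le\sigma_0/2$ it gives
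$$\sum_{\pi\in\mathcal F(T)}|F_\pi(\tfrac12+\sigma)-1|^2\ll T^{d-2\delta\sigma/5}. \tag{15}$$

Suppose $L(s,\pi)$ vanishes to order at least $r$ at $\frac12$. Cauchy's formula for $F_\pi(s)/(s-\frac12)^r$ gives
$$|F_\pi(\tfrac12+\sigma)|\le2^{1-r}\int_0^1\big|F_\pi(\tfrac12+2\sigma e^{2\pi iu})\big|\,du.$$
Sum the inequality $1\le2|F_\pi(\frac12+\sigma)-1|^2+2|F_\pi(\frac12+\sigma)|^2$ over these $\pi$. By (15) and (6), their number is
$$\ll T^d\big(T^{-2\delta\sigma/5}+4^{-r}T^{B\sigma}\big).$$

The order of vanishing is always $O(\log T)$ [IK, Proposition 5.7], so we may assume $r\ll\log T$. Take $\sigma=c'r/\log T$, with $c'$ so small that $\sigma\le\sigma_0/2$ and $Bc'\le1$. The bound becomes $O(T^de^{-cr})$. ∎

### Proof of Theorem 3

The upper bound is contained in (7).

For the lower bound, consider the adjoint $H_h^*$, which has eigenvalue $\overline{\lambda_\pi(h)}$. It sums over the overlattices of index $h$. After scaling these by $h$, it is a Hecke operator supported on index $h^{n-1}$, with values in $[0,1]$. All the numbers $\tau(H_mH_h^*)$ are non-negative, and $\tau(H_hH_h^*)=\|H_h\|_2^2\ge1$. Proposition 8 therefore gives
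$$\Big|\sum_\pi\Psi_{1/2}(\nu_\pi)w(\pi)L(\tfrac12,\pi)\overline{D_0(\pi)}\Big|\gg T^d\sum_{h\le\sqrt Z}\frac1h\gg T^d\log T.$$
We truncate as in the proof of Theorem 1, using (7) in place of (6). For a large constant $C$ we obtain
$$\sum_{\pi\in\mathcal F(CT)}|L(\tfrac12,\pi)D_0(\pi)|\gg T^d\log T.$$
Cauchy–Schwarz and the bound (7) for $D_0$ now give $\sum_{\pi\in\mathcal F(CT)}|L(\frac12,\pi)|^2\gg T^d\log T$. Replacing $T$ by $T/C$ completes the proof. ∎
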